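\documentclass[conference]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\tr}{tr}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ev}[1]{\langle #1\rangle}

\title{Correcting the Exploration Bias of Quantum Measurements: Nearly Optimal Online Shadow Tomography}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to logarithmic factors, how many copies of a quantum state are needed to estimate $m$ adaptively chosen observables to accuracy $\eps$. In unrestricted dimension the answer is $\sqrt m/\eps+1/\eps^2$, where the best previous bound was $\sqrt m/\eps^2$. In dimension $d$ we improve $\sqrt{\ln d}\,\ln m/\eps^3$ to $\sqrt{\ln d}\,\ln m/\eps^2$ times a power of $\ln(1/\eps)$, which is optimal up to that power in a wide range of parameters. The proof turns the Fenchel--Young inequality, which Jiao, Han and Weissman used to bound the exploration bias, into an operator potential that lets the algorithm correct both this bias and the damage done by measurement.
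\end{abstract}

\section{Introduction}

Consider an experimenter who holds $n$ copies of an unknown state $\rho$ on $\mathbb C^d$. An analyst submits $m$ Hermitian matrices $A$ with $\|A\|\le1$, one at a time. The experimenter must estimate each $\tr(\rho A)$ before the next matrix arrives, and the analyst may use all earlier answers. Let $n^*(m,d,\eps,\delta)$ be the least $n$ for which, whatever the state and the analyst, all answers can be made $\eps$-accurate with probability at least $1-\delta$. How large is $n^*$?

This is \emph{online shadow tomography}. Shadow tomography was introduced by Aaronson~\cite{Aar}, and its online form was studied in~\cite{AR,BO}. For diagonal matrices it is the problem of adaptive data analysis~\cite{DFH,BNS}. B\u adescu and O'Donnell~\cite{BO} obtained the bound $\tilde O(\ln^2m\,\ln d/\eps^4)$. The best bound we know of is due to Chen, O'Donnell, Pelecanos and Wright, and matches the classical rates of~\cite{BNS}.

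\begin{theorem}\cite{COPW}\label{thm.old}
For constant $\delta$,
\begin{align}
n^*\lesssim\min\Big\{\frac{\sqrt m}{\eps^2},\ \frac{\sqrt{\ln d}\,\ln m}{\eps^3}\Big\}.
\end{align}
\end{theorem}

Two features of this result prompted the present work.
\begin{enumerate}
\item Each term exceeds the corresponding lower bound~\cite{SU,LT} by a factor of about $1/\eps$; see also the discussion in~\cite{WLWY}. The classical gap is the subject of the recent preprint~\cite{GLL}, and we claim nothing new for commuting observables. In the quantum problem the sample cannot be read, and measuring one observable alters the others.
\item Both terms are essentially optimal for classical algorithms whose answers also stay close to the sample means~\cite{NSSSU,LT}. An improvement must therefore extract accurate answers from copies that have already become biased.
\end{enumerate}

Our contributions are as follows.
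\begin{itemize}
\item We remove the extra factor $1/\eps$ from both terms, up to logarithms and an unavoidable additive $1/\eps^2$. The resulting rates match the lower bounds up to logarithmic factors.
\item We obtain them from a quantum threshold search procedure that raises up to $M$ alarms among $T$ adaptive tests at accuracy $\alpha$. It uses $(\sqrt M/\alpha+1/\alpha^2)\ln T$ copies, up to a power of $\ln(1/\alpha)$.
\item We give a new use for the method of Jiao, Han and Weissman~\cite{JHW}. Extending Russo and Zou~\cite{RZ}, they bounded the bias of a selected measurement by its $2$-norm times the square root of a dependence measure suited to that norm. We show that an operator version of their inequality limits \emph{how often a bias correction has to be revised}.
\end{itemize}

\section{Preliminaries}\label{sec.prelim}

We write $a\lesssim b$ if $a\le Cb$ for an absolute constant $C$. A \emph{contraction} is a Hermitian matrix of operator norm at most $1$. We write $\{X,Y\}=XY+YX$, use $\preceq$ for the semidefinite order, and identify scalars with multiples of $I$. The expectation of $X$ in the state under discussion is $\ev X$. The analyst may know $\rho$ and communicates classically. By conditioning on its coins we may take it to be deterministic.

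For the analysis only, we regard each copy of $\rho$ as half of a fixed purification $\psi\in\mathbb C^d\otimes\mathbb C^d$. Matrices on $\mathbb C^d$ act on the first factor. Put
\begin{align}
\Pi=I-|\psi\rangle\langle\psi|,\qquad v(F)=\tr(\rho F^2)=\|F\psi\|^2 .
\end{align}
Our dependence measure is $\ev\Pi$, computed in the state conditioned on all outcomes so far and averaged over copies. It vanishes initially. This way of accounting for damage comes from~\cite{COPW}.

For a contraction $F$ and a unit vector $x$,
\begin{align}\label{eq.Fx}
\|Fx\|\le\sqrt{v(F)}+\|\Pi x\| .
\end{align}
For Hermitian $B$ and any state of one purified copy, the Fuchs--van de Graaf inequality~\cite{FG} gives
\begin{align}\label{eq.fg}
|\ev B-\tr(\rho B)|\le2\|B\|\sqrt{\ev\Pi}.
\end{align}

\begin{definition}[Soft test]
Fix $\lambda\ge1$ and let $f_1(x)=(1+e^{-\lambda x})^{-1/2}$, $f_0(x)=f_1(-x)$, so that $f_0^2+f_1^2=1$. The soft test of a Hermitian operator $X$ is the measurement with Kraus operators $K_c=f_c(X)$, $c\in\{0,1\}$. The outcome $c=1$ is called a click.
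\end{definition}

The outcome nearly determines the sign of $\ev X$ \emph{after} the test. This is the analogue of the posterior accuracy argument of~\cite{Jung}.

\begin{lemma}\label{lem.post}
Let $c$ be the outcome of the soft test of $X$, and let $\xi$ be the expectation of $X$ in the resulting state. For $\gamma>0$,
\begin{align}
\E\big((-1)^c\xi-\gamma/4\big)_+\le e^{-\lambda\gamma/4}.
\end{align}
\end{lemma}
\begin{proof}
By Jensen's inequality the left side is at most $\sum_c\ev{f_c(X)^2((-1)^cX-\gamma/4)_+}$, computed in the state before the test. Since $f_c(x)^2\le e^{-\lambda(-1)^cx}$ and $\sup_{u\ge0}ue^{-\lambda u}\le1/e$, each of the two terms is at most $e^{-\lambda\gamma/4}/e$.
\end{proof}

\begin{definition}[Threshold search]
A $(T,M,\alpha)$ threshold search receives adaptively chosen calls $(A,\theta)$, where $A$ is a contraction and $\theta\in\mathbb R$. It replies ``pass'' or ``alarm'' to each, and halts after $T$ calls or $M$ alarms. A pass is correct if $\tr(\rho A)\le\theta+\alpha$. An alarm is correct if $\tr(\rho A)\ge\theta-\alpha$.
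\end{definition}

\section{Main results}

\begin{theorem}\label{thm.search}
For all integers $T,M\ge1$ and $0<\alpha\le1/2$, in every dimension, there is a $(T,M,\alpha)$ threshold search whose replies are all correct with probability at least $19/20$, and which uses
\begin{align}
n\lesssim\ln^3\frac1\alpha\,\ln\frac T\alpha\,\Big(\frac{\sqrt M}{\alpha}+\frac{\ln(1/\alpha)}{\alpha^2}\Big)
\end{align}
copies of $\rho$.
\end{theorem}

\begin{theorem}\label{thm.main}
For $m\ge1$, $d\ge2$ and $0<\eps,\delta\le1/2$,
\begin{align}
n^*\lesssim\ln^4\frac1\eps\,\ln\frac m\eps\,\ln\frac1\delta\,
\min\Big\{\frac{\sqrt m}{\eps}+\frac1{\eps^2},\frac{\sqrt{\ln d}}{\eps^2}\Big\}.
\end{align}
\end{theorem}

Taking $m=n$ gives the following. The dimension-free error that Theorem~\ref{thm.old} gives in this case is of order $n^{-1/4}$.

\begin{corollary}
In any dimension, $n\ge2$ copies suffice to estimate $n$ adaptively chosen contractions within $O(\ln^5n/\sqrt n)$, with probability at least $9/10$.
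\end{corollary}

Theorem~\ref{thm.main} follows from Theorem~\ref{thm.search} by standard reductions. One of them is the next lemma, which is proved in the Appendix; compare~\cite{Blanc}.

\begin{lemma}\label{lem.median}
$n^*(m,d,\eps,\delta)\lesssim\ln(1/\delta)\,n^*(m,d,\eps,1/20)$ for $\delta\le1/2$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
By Lemma~\ref{lem.median}, it suffices to give algorithms that are accurate whenever all replies of the threshold search are correct.

For the first term, take $\alpha=\eps/2$. For each query $A$, bisect $[-1,1]$ a total of $\lceil\log_2(2/\eps)\rceil$ times, keeping the lower half after a pass and the upper half after an alarm. The final interval has length at most $\eps$ and lies within $\alpha$ of $\tr(\rho A)$, so its midpoint is $\eps$-accurate. Apply Theorem~\ref{thm.search} with $T=M=m\lceil\log_2(2/\eps)\rceil$.

For the second term we may assume $m\ge\ln d$, since otherwise it follows from the first. We use matrix multiplicative weights~\cite{HR,ACHKN} with $\alpha=\eps/3$. Keep a hypothesis state $\sigma\propto e^{\alpha G}$, starting from $G=0$. Given $A$, make the calls $(A',\tr(\sigma A')+2\alpha)$ for $A'=A$ and $A'=-A$. If both pass, answer $\tr(\sigma A)$, which is $\eps$-accurate. At an alarm, add $A'$ to $G$ and start the query again.

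By the Golden--Thompson inequality and Hoeffding's lemma, an alarm changes the relative entropy $D(\rho\|\sigma)$ by at most
\begin{align*}
&-\alpha\tr(\rho A')+\ln\tr(\sigma e^{\alpha A'})\\
&\qquad\le-\alpha\tr((\rho-\sigma)A')+\alpha^2/2\le-\alpha^2/2 .
\end{align*}
The relative entropy is nonnegative and initially at most $\ln d$. We may therefore take $M=\lfloor2\alpha^{-2}\ln d\rfloor+1$ and $T=2(m+M)$. Then $\ln(T/\alpha)\lesssim\ln(m/\eps)$, and Theorem~\ref{thm.search} gives the claim.
\end{proof}

\section{The path from bounding the bias to correcting it}

One derivation of the $2$-norm bound in~\cite{JHW} starts from the Fenchel--Young inequality
\begin{align}\label{eq.fy}
\E_Q[f+f^2/2]-\E_Pf+\tfrac12\chi^2(P\|Q)\ge0 .
\end{align}
Let $P$ be the population and $Q$ the law of a sample point given the past answers. View the left side as a function of $f$. Its derivative in a direction $g$ is $\E_Q[(1+f)g]-\E_Pg$, which is the bias of the estimate of $\E_Pg$ that weights the sample by $1+f$. Whenever this bias is found to be large, a small change of $f$ lowers the left side by a definite amount. By~\eqref{eq.fy}, the total decrease is limited by the divergence.

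To prove Theorem~\ref{thm.search} along these lines we need four things: an operator form of~\eqref{eq.fy}, a way to keep the weights bounded, a bound on the damage caused by a test, and a way to detect bias without knowing $\rho$.

\subsection{A Fenchel--Young inequality for operators}

For a contraction $F$, define the one-copy operator
\begin{align}
h(F)=F+\tfrac12F^2-\tr(\rho F)+11\,\Pi .
\end{align}

\begin{lemma}\label{lem.fy}
$\frac18\big(v(F)+\Pi\big)\preceq h(F)\preceq14$.
\end{lemma}
\begin{proof}
The upper bound is the triangle inequality. For the lower bound write a unit vector as $x=a\psi+\chi$ with $\chi\perp\psi$, and put $q=\|\chi\|^2$, $v=v(F)$. Then
\begin{align*}
\langle x,(F-\tr(\rho F))x\rangle&\ge-2\sqrt{vq}-2q\ge-v/8-10q,\\
\|Fx\|^2&\ge\tfrac12(1-q)v-q\ge v/2-3q/2 .
\end{align*}
Hence $\langle x,h(F)x\rangle\ge v/8+q/4$.
\end{proof}

\subsection{Bounded weights through a M\"obius flow}

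Repeatedly adding queries $A$ to $F$ would make $\|F\|$ large. We move instead in the direction $A-FAF$, the classical generator of M\"obius transformations of the matrix ball.

\begin{lemma}\label{lem.step}
Let $F,A$ be contractions and $|t|\le1$. Put $V=A-FAF$, $B=V+\frac12\{F,V\}$ and $F'=(F+tV)/(1+2t^2)$. Then $F'$ is a contraction, and
\begin{align}
h(F')-h(F)\preceq t\big(B-\tr(\rho V)\big)+14t^2 .
\end{align}
\end{lemma}
\begin{proof}
Let $D=I-F$ and $G=A(I+F)/2$. Then $0\preceq D\preceq2$, $\|G\|\le1$ and $V=DG+G^*D$. Therefore
\begin{align*}
I-F-tV=(I-tG)^*D(I-tG)-t^2G^*DG\succeq-2t^2 .
\end{align*}
Replacing $(F,t)$ by $(-F,-t)$ leaves $V$ unchanged and gives $I+F+tV\succeq-2t^2$. Thus $\|F'\|\le1$.

Next, $\Delta=F'-F=tV-2t^2F'$ has norm at most $4|t|$, and
\begin{align*}
h(F')-h(F)=\Delta+\tfrac12\{F,\Delta\}-\tr(\rho\Delta)+\tfrac12\Delta^2 .
\end{align*}
Replacing $\Delta$ by $tV$ in the first three terms costs at most $6t^2$ in norm. The last term has norm at most $8t^2$.
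\end{proof}

The part $FAF$ of the query is left over. It carries a factor $F$ on both sides, so $\|FAF\psi\|^2\le v(F)$. When $v(F)$ is small, this part can be measured on other copies with less damage. We iterate this observation.

A \emph{block} consists of $L$ disjoint \emph{banks} of $k$ copies each, together with contractions $F_1,\dots,F_L$, which are stored classically and are initially $0$. For a one-copy operator $X$, let $[X]_i$ be its average over the copies of bank $i$. Given a contraction $A$, put $A_1=A$ and
\begin{gather*}
A_{i+1}=F_iA_iF_i,\qquad V_i=A_i-A_{i+1},\\
B_i=V_i+\tfrac12\{F_i,V_i\}.
\end{gather*}
Then $\|A_i\|\le1$, $\|V_i\|\le2$ and $\|B_i\|\le4$. The \emph{reading} and the \emph{potential} of the block are
\begin{align}
Y(A)=\sum_{i=1}^L[B_i]_i,\qquad H=\sum_{i=1}^L2^i[h(F_i)]_i .
\end{align}
The reading is linear in $A$ and is an observable known to the experimenter. The potential is used only in the analysis.

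Write $v_i=v(F_i)$ and $q_i=\ev{[\Pi]_i}$. By Lemma~\ref{lem.fy}, in every state of the block,
\begin{align}\label{eq.small}
\sum_{i=1}^L2^i(v_i+q_i)\le8\ev H .
\end{align}
We have $\sum_iV_i=A-A_{L+1}$ and $|\tr(\rho A_{L+1})|\le v_L$. Also $|\tr(\rho(B_i-V_i))|\le\|F_i\psi\|\|V_i\psi\|\le2\sqrt{v_i}$. Together with~\eqref{eq.fg}, these give
\begin{align}\label{eq.bias}
|\ev{Y(A)}-\tr(\rho A)|\le v_L+\sum_{i=1}^L\big(8\sqrt{q_i}+2\sqrt{v_i}\big).
\end{align}

A \emph{step of size $\tau$ along $A$}, where $|\tau|\le1$, applies Lemma~\ref{lem.step} simultaneously to all pairs $(F_i,A_i)$ with $t=2^{-i}\tau$. It does not touch the copies. Summing with the weights $2^i$, the new potential $H'$ satisfies
\begin{align}\label{eq.step}
H'-H\preceq\tau\big(Y(A)-\tr(\rho A)+\zeta\big)+14\tau^2,
\end{align}
where $\zeta=\tr(\rho A_{L+1})$ and $|\zeta|\le v_L$.

\subsection{The damage caused by a test}

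As in~\cite{COPW}, we charge the damage to the click outcome. Here it is essential that the bound does not grow with the weights $2^i$.

\begin{lemma}\label{lem.damage}
Let $\lambda/k\le1/4$ and $\kappa=(400\lambda/k)^2$. For a contraction $A$ and $\theta\in\mathbb R$, the soft test of $Y(A)-\theta$ satisfies
\begin{align}
K_0HK_0+K_1HK_1\preceq H+\kappa K_1(I+H)K_1 .
\end{align}
\end{lemma}
\begin{proof}
Put $\nu=\lambda/k$. Fix one copy in bank $i$, and let $B=B_i$ and $h=h(F_i)$ act on it. We first show
\begin{align}\label{eq.site}
\sum_cK_chK_c-h\preceq264\nu^2K_1(B^2+h)K_1 .
\end{align}
Write $Y(A)-\theta=U+B/k$, where $U$ acts on the other copies. Since $U$ commutes with $B$ and $h$, we may work on an eigenspace $U=u$.

We have $|f_c'|\le\lambda f_1/2$ for $c=0,1$, and $0\le(\ln f_1)'\le\lambda/2$. For $|x|\le4$ it follows that
\begin{align}
|f_c(u+x/k)-f_c(u)|&\le\nu f_1(u)|x|,\label{eq.diff}\\
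|f_1(u)/f_1(u+x/k)-1|&\le\nu|x| .\label{eq.ratio}
\end{align}
Let $\Delta_c=K_c-f_c(u)$ and $w=\nu^2f_1(u)^2$. These operators are functions of $B$, so~\eqref{eq.diff} gives $\Delta_c^2\preceq wB^2$ and $\Delta_c^4\preceq16w^2B^2$. Since $\sum_cK_c^2=I$, the left side of~\eqref{eq.site} equals $-\frac12\sum_c[K_c,[K_c,h]]$. Scalars drop out of commutators, so this is
\begin{align*}
&\sum_c\Big(\Delta_ch\Delta_c-\tfrac12\{\Delta_c^2,h\}\Big)\\
&\quad\preceq\sum_c\Big(14\Delta_c^2+\frac{\Delta_c^4}{2w}+\frac{wh^2}2\Big)\preceq44\,wD,
\end{align*}
where $D=B^2+h$ satisfies $0\preceq D\preceq30$. By~\eqref{eq.ratio}, $f_1(u)=(I+E)K_1$ for a function $E$ of $B$ with $E^2\preceq B^2/16$. Hence
\begin{align*}
f_1(u)^2D&=K_1(I+E)D(I+E)K_1\\
&\preceq K_1(2D+60E^2)K_1\preceq6K_1DK_1,
\end{align*}
which proves~\eqref{eq.site}.

Now set $F_0=I$ and $v_0=1$. For a unit vector $x$ we have $\|V_ix\|\le\|F_{i-1}x\|+\|F_ix\|$. By~\eqref{eq.Fx},
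\begin{align*}
\|B_ix\|&\le\tfrac32\|V_ix\|+\|F_ix\|\\
&\le\tfrac32\sqrt{v_{i-1}}+\tfrac52\sqrt{v_i}+4\|\Pi x\| .
\end{align*}
The Cauchy--Schwarz inequality and Lemma~\ref{lem.fy} give
\begin{align*}
B_i^2\preceq25(v_{i-1}+v_i+\Pi)\preceq25v_{i-1}+200\,h(F_i).
\end{align*}
By~\eqref{eq.small}, $\sum_i2^iv_{i-1}\preceq2+16H$. Thus
\begin{align*}
\sum_i2^i[B_i^2+h(F_i)]_i\preceq50+601H .
\end{align*}
Average~\eqref{eq.site} over each bank, sum with weights $2^i$, and use $264\cdot601\le400^2$.
\end{proof}

\subsection{Detection through a chain of blocks}

We use $J$ blocks, each of which checks the one before it, in the spirit of a reusable holdout~\cite{DFH2}. When two neighbours disagree we cannot tell which is wrong, so we correct both. The earlier block takes twice the step and has half the weight, which makes the unknown $\tr(\rho A)$ cancel. The parameters are
\begin{gather*}
J=\Big\lceil2\log_2\frac{150}\alpha\Big\rceil,\qquad
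\gamma=\frac\alpha{2J},\qquad \eta=\frac\gamma{400},\\
L=\Big\lceil\log_2\frac{32}\gamma\Big\rceil,\qquad
\lambda=\frac4\gamma\ln\frac{100\cdot2^{J+1}T}\gamma,\\
k=\big\lceil400\lambda\max\{10\sqrt M,\,160/\gamma\}\big\rceil .
\end{gather*}
The number of copies is $JLk$, which obeys the bound in Theorem~\ref{thm.search}. Moreover $\lambda/k\le1/4$, and
\begin{align}\label{eq.kappa}
\kappa\le\frac1{100M},\qquad\kappa\le\frac{\eta\gamma}{64}\le\frac1{2J}.
\end{align}

Let $Y_j$ and $H_j$ be the reading and the potential of block $j$. A call $(A,\theta)$ is handled as follows.
\begin{enumerate}
\item Put $s_1=1$ and $\theta_1=\theta$. For $j=1,\dots,J$, perform the soft test of $Y_j(s_jA)-\theta_j$. With $c_j$ its outcome, put
\begin{align*}
s_{j+1}=(-1)^{c_j}s_j,\qquad\theta_{j+1}=(-1)^{c_j}\theta_j+\gamma .
\end{align*}
\item Let $g_j=s_jc_j$ for $2\le j\le J$, and $g_1=g_{J+1}=0$. In each block $j$, take a step of size $\tau_j=\eta(g_{j+1}-g_j/2)$ along $A$.
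\item Reply ``pass'' if $s_{J+1}=1$, and ``alarm'' otherwise.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm.search}]
Given all outcomes so far, the purified blocks are in a product state, because every test acts on a single block. Let $z_j=\ev{H_j}\ge0$ in this state, and $Z=\sum_j2^jz_j$. Initially $Z=0$.

Condition on the history before a call, and suppose $Z<1$. Let $\mu=\tr(\rho A)$. Let $y_j$ and $\tilde z_j$ be the expectations of $Y_j(A)$ and $H_j$ after the tests but before the steps. Let $Z'$ be the value of $Z$ after the steps. Define
\begin{gather*}
r_j=\big((-1)^{c_j}(s_jy_j-\theta_j)-\gamma/4\big)_+,\\
\Xi=\sum_{j=1}^J2^jr_j,\qquad S=\sum_{j=2}^J2^jc_j .
\end{gather*}
Lemma~\ref{lem.post}, Markov's inequality and the choice of $\lambda$ give
\begin{align}\label{eq.r}
\E\,\Xi\le\frac1{100T},\qquad\mathbb P(r_J>\gamma/2)\le\frac1{100T}.
\end{align}

\emph{Effect of the steps.} By the definition of $r_j$,
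\begin{align}\label{eq.claim}
s_{j+1}y_j\le\theta_{j+1}-3\gamma/4+r_j .
\end{align}
If $c_j=1$, the same definition gives $s_jy_j\ge\theta_j-\gamma/4-r_j$. So for $j\ge2$ with $c_j=1$,
\begin{align*}
s_j(y_{j-1}-y_j)\le-\gamma/2+r_{j-1}+r_j .
\end{align*}
Let $\zeta_j$ be the remainder in~\eqref{eq.step} for block $j$. Since $z_j\le1/2$, \eqref{eq.small} gives $|\zeta_j|\le4\cdot2^{-L}\le\gamma/8$. With $b_j=y_j-\mu+\zeta_j$, summation by parts yields
\begin{align*}
\sum_{j=1}^J2^j\tau_jb_j=\eta\sum_{j=2}^J2^{j-1}g_j(b_{j-1}-b_j)\le-\frac{\eta\gamma}8S+\Xi .
\end{align*}
Since $\tau_j^2\le2\eta^2(g_{j+1}^2+g_j^2/4)$, we also have
\begin{align*}
14\sum_j2^j\tau_j^2\le21\eta^2S\le\eta\gamma S/16 .
\end{align*}
Now~\eqref{eq.step} and~\eqref{eq.kappa} give
\begin{align}\label{eq.gain}
Z'\le\sum_j2^j\tilde z_j-4\kappa S+\Xi .
\end{align}

\emph{Effect of the tests.} Apply Lemma~\ref{lem.damage} to block $j$, conditionally on $c_1,\dots,c_{j-1}$. This gives
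\begin{align}\label{eq.loss}
\E[(1-\kappa c_j)\tilde z_j]\le z_j+\kappa\,\E c_j .
\end{align}

\emph{The potential stays below $1$.} Let $N=\sum_jc_j$ and $\omega=(1-\kappa)^N$. Then $1/2\le\omega\le1-\kappa c_j$ for every $j$, and $1-\omega\le\kappa N\le\kappa(c_1+S/4)$. By~\eqref{eq.gain},
\begin{align*}
\min\{Z',1\}&\le\omega Z'+1-\omega\\
&\le\sum_j2^j(1-\kappa c_j)\tilde z_j+\kappa c_1-\tfrac74\kappa S+\Xi .
\end{align*}
Take expectations, and use~\eqref{eq.loss} with $\sum_j2^jc_j=2c_1+S$:
\begin{align*}
\E\min\{Z',1\}\le Z+3\kappa\,\E[c_1-S/4]+\E\,\Xi .
\end{align*}
The quantity $c_1-S/4$ is positive only when block $1$ alone clicks. In that case it equals $1$ and the reply is an alarm. Therefore
\begin{align}
\E\min\{Z',1\}\le Z+3\kappa\,\mathbb P(\text{alarm})+\frac1{100T}.
\end{align}
Sum this over the calls, stopping when $Z$ first reaches $1$ or the search halts. There are at most $T$ calls and $M$ alarms, so
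\begin{align*}
\mathbb P(Z\ge1\text{ after some call})\le3\kappa M+0.01\le0.04 .
\end{align*}

\emph{Correctness.} By the last display and~\eqref{eq.r}, with probability at least $0.95$ every call has $Z<1$, $Z'<1$ and $r_J\le\gamma/2$. Consider block $J$ during such a call. By~\eqref{eq.small} and $Z<1$, its matrices before the step satisfy $v_i\le8\cdot2^{-i-J}$. The step leaves the state unchanged, so by~\eqref{eq.small} and $Z'<1$, its state after the test satisfies $q_i\le8\cdot2^{-i-J}$. Then~\eqref{eq.bias} gives
\begin{align*}
|y_J-\mu|\le75\cdot2^{-J/2}\le\alpha/2 .
\end{align*}
By~\eqref{eq.claim}, $s_{J+1}y_J\le\theta_{J+1}$. By induction on $j$, $|\theta_{J+1}-s_{J+1}\theta|\le J\gamma=\alpha/2$. Hence $s_{J+1}(\mu-\theta)\le\alpha$, which says that the reply is correct.
\end{proof}

\section{Tightness of the bounds}

The matching lower bounds are classical, and are essentially those of Steinke and Ullman~\cite{SU} and Lyu and Talwar~\cite{LT}. To make the ranges of the parameters explicit, we derive them from the following consequence of the information-theoretic attack in~\cite{SU}, using the composition idea of~\cite{BUV,LT}.

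\begin{lemma}\cite{SU}\label{lem.su}
There is a constant $C_1$ such that for every $n_0\ge1$ there is a randomized adversary with the following property. It chooses a distribution on a set $\mathcal X$ of size at most $2^{C_1n_0^2}$, and adaptively asks for the means of $\ell\le C_1n_0^2$ functions $\mathcal X\to[-1,1]$. Any algorithm holding $n_0$ independent samples has probability at most $1/2$ of answering $9\ell/10$ or more of them within $1/2$.
\end{lemma}

\begin{theorem}\label{thm.lower}
There are constants $c,C>0$ such that the following hold for $\eps\le c$ and $\delta=1/10$.
\begin{enumerate}
\item If $d>2^m$, then $n^*\gtrsim\sqrt m/\eps+1/\eps^2$.
\item If $m,d\ge2$, $m\ge(\eps^{-1}\ln d)^C$ and $d\ge(\eps^{-1}\ln m)^C$, then $n^*\gtrsim\sqrt{\ln d}\,\ln m/\eps^2$.
\end{enumerate}
\end{theorem}
\begin{proof}
For diagonal $\rho$, the state $\rho^{\otimes n}$ is a mixture of basis states. A quantum algorithm can thus be simulated from $n$ classical samples, and it suffices to treat classical algorithms.

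1) A single Bernoulli mean requires order $1/\eps^2$ samples, so we may assume $m\ge C_1$. Take $n_0=\lfloor\sqrt{m/C_1}\rfloor$. Give the adversary's distribution weight $2\eps$, and put the remaining mass on a new point where all queries vanish. Dividing $\eps$-accurate answers by $2\eps$ gives error at most $1/2$. If $n\le n_0/(20\eps)$, then with probability at least $9/10$ we can draw $n$ samples of the mixture using at most $n_0$ original samples. The overall success probability is at least $8/10$, contradicting Lemma~\ref{lem.su}.

2) Take $n_0=\lfloor\sqrt{(\log_2d)/(2C_1)}\rfloor$ and $R=\lfloor c'\eps^{-2}\ln m\rfloor$ for a small constant $c'$. Then $\ell\le\ln d$ and $R|\mathcal X|\le d$. Call $z\in[-2,2]^R$ \emph{spread} if at least $R/100$ of its coordinates exceed $1/2$ in absolute value.

Fix a spread $z$ and let $s$ be uniform on $\{\pm1\}^R$. Split the large coordinates into $g=\lceil30000\,\eps^2R\rceil$ groups, each of size at least $u=R/(200g)$. By symmetry and the Paley--Zygmund inequality, each group contributes at least $\sqrt u/4$ to $s\cdot z$ with probability at least $3/32$. The other coordinates contribute a nonnegative amount with probability at least $1/2$. For small $c'$ this gives
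\begin{align*}
\mathbb P(s\cdot z>3\eps R)\ge\tfrac12(3/32)^g\gtrsim m^{-1/4}.
\end{align*}
The spread vectors contain an $\eps$-net in the maximum norm of size at most $(5/\eps)^R$. By a union bound, there is a set $\mathcal S$ of $O(m^{1/4}R\ln(1/\eps))$ sign vectors such that every spread $z$ has $s\cdot z>2\eps R$ for some $s\in\mathcal S$. Our assumptions give $\ell|\mathcal S|\le m$.

Run $R$ independent copies of the adversary. Form a distribution on $\{1,\dots,R\}\times\mathcal X$ by drawing a uniform label $p$ and then a point from the distribution of adversary $p$. In each round, given their queries $\phi_1,\dots,\phi_R$, ask for the mean of $(p,x)\mapsto s_p\phi_p(x)$ for every $s\in\mathcal S$. Choose $\hat z\in[-1,1]^R$ such that each $s\cdot\hat z/R$ is within $\eps$ of its answer (or $\hat z=0$ if there is none), and return $\hat z_p$ to adversary $p$.

If all answers are $\eps$-accurate, then in every round the difference between $\hat z$ and the vector of true means is not spread. At most $R/10$ adversaries then receive more than $\ell/10$ answers with error above $1/2$. Now place one real adversary at a uniformly random label and simulate the others. If $n\le n_0R/10$, then with probability at least $9/10$ this needs at most $n_0$ real samples. The resulting algorithm succeeds with probability at least $7/10$, contradicting Lemma~\ref{lem.su}.
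\end{proof}

For $\delta=1/10$, Theorem~\ref{thm.main} is therefore tight within a factor $O(\ln^4(1/\eps)\ln(m/\eps))$ in the first range, and within $O(\ln^4(1/\eps))$ in the second.

\section{Discussions}

\subsection{Bounding the bias and correcting it}

Used directly, \eqref{eq.fg} guarantees accuracy $\eps$ only while $\ev\Pi\lesssim\eps^2$. Each click at resolution $\eps$ adds about $1/(n\eps)^2$ to $\ev\Pi$, so $M$ clicks lead to $n\approx\sqrt M/\eps^2$ and to the rates of Theorem~\ref{thm.old}. In our algorithm the first bank of the first block may reach $\ev\Pi$ of constant order, which accounts for the gain of $1/\eps$. As in~\cite{JHW}, the dependence measure has to be paired with the right norm. Lemma~\ref{lem.fy} holds because the cross term is controlled by the $2$-norm $\sqrt{v(F)}$ and can be absorbed by $F^2/2$. The operator norm alone would not suffice.

\subsection{Remaining questions}

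We have not determined the logarithmic factors, and we do not claim tightness outside the ranges of Theorem~\ref{thm.lower}, for instance when $d$ is small enough for full tomography. The lower bounds use adaptivity, so they say nothing about observables known in advance. Finally, the algorithm stores $d\times d$ matrices and measures many copies jointly. It would be interesting to attain the dimension-free rate efficiently for succinctly described observables.

\appendix
\section*{Proof of Lemma~\ref{lem.median}}

Take an odd number $r\ge\log_2(1/\delta)$ of independent instances of an algorithm with failure probability at most $1/20$. Give every query to all of them and return the median answer. Fix $\rho$, and say that an instance fails if any of its answers is not $\eps$-accurate.

For a history $\mathsf h$ of one instance, let $u(\mathsf h)$ be the supremum of $\E[9^{\mathbf 1\{\text{failure}\}}\mid\mathsf h]$ over all ways for an analyst to continue. For the empty history $u\le1+8/20=1.4$. Whatever the next query is, the conditional expectation of the next value of $u$ is at most its current value. Given the joint history, the instances answer independently, each according to the law determined by its own history. The product of their values of $u$ is thus a supermartingale, and the number $W$ of failing instances satisfies $\E\,9^W\le1.4^r$. A median can be inaccurate only if $W\ge r/2$, which has probability at most $(1.4/3)^r\le\delta$. \hfill$\square$

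\end{document}
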